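\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\TV}{\mathsf{TV}}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfb}{\mathfrak{b}}
\newcommand{\mfc}{\mathfrak{c}}
\newcommand{\mcL}{\mathcal{L}}

\title{A Short Proof of Strong Spatial Mixing for Colorings on Trees,\\ down to $\Delta+1$ Colors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chen, Liu, Mani, and Moitra proved that random $q$-colorings of trees of maximum degree $\Delta$ have \emph{strong spatial mixing (SSM)} when $q\ge\Delta+3$. We give a short, elementary proof of their theorem, which also lowers the number of colors.
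\begin{itemize}
\item[(1)] SSM holds on trees when $q\ge\Delta+2$. The contraction step consists of one application of Cauchy--Schwarz and the inequalities $xe^{-x}\le 1/e$ and $2-x\le e^{1-x}$.
\item[(2)] With one more page, the argument reaches $q\ge\Delta+1$, the conjectured and optimal threshold.
\end{itemize}
As a consequence, the Glauber dynamics mixes in $O_\Delta(n\log n)$ steps on graphs of sufficiently large constant girth when $q\ge\Delta+2$. The argument also gives SSM for the antiferromagnetic Potts model on trees when $q\ge(1-\beta)(\Delta+1)$.
\end{abstract}

\section{Introduction}

Random proper $q$-colorings of a graph of maximum degree $\Delta$ are expected to be easy to sample as soon as $q$ exceeds $\Delta$. The usual explanation is that distant vertices are then nearly independent, and remain so after other vertices have been pinned to fixed colors. To make this precise, let $\mu$ be the uniform distribution on proper colorings, and let $\mu_r^\sigma$ be the law of the color of a vertex $r$ given a pinning $\sigma$.

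\begin{defn}[Strong Spatial Mixing]
We say that $\mu$ has \emph{strong spatial mixing (SSM)} with rate $\theta<1$ and constant $C$ if
\[
\norm{\mu_r^\sigma-\mu_r^\tau}_{\TV}\le C\theta^K
\]
for any two pinnings $\sigma,\tau$ of the same set $\Lambda$ and any $r\notin\Lambda$. Here $K$ is the distance from $r$ to the nearest vertex at which $\sigma$ and $\tau$ disagree.
\end{defn}

When $q\le\Delta$, a coloring of the leaves of a deep regular tree can determine the color of the root \cite{BW02}. This has long been believed to be the only obstruction.

\begin{conj}[Folklore]\label{conj}
If $q\ge\Delta+1$, then $q$-colorings of trees of maximum degree $\Delta$ have SSM, with a rate and constant that do not depend on the tree.
\end{conj}

Jonasson \cite{Jon02} proved the weaker property of uniqueness on regular trees for $q\ge\Delta+1$. SSM was established for four colors on the binary tree by Ge and \v{S}tefankovi\v{c} \cite{GS11}, for $q$ above roughly $1.76\Delta$ by Gamarnik, Katz, and Misra \cite{GKM15}, and for $q\ge1.59\Delta+O(1)$ by Efthymiou et al.\ \cite{EGHSV19}. Chen, Liu, Mani, and Moitra \cite{CLMM23} then reached $q\ge\Delta+3$. To our knowledge, theirs is the best earlier bound and the only earlier proof for $q=\Delta+O(1)$. It combines a potential function, weighted norms of Jacobians, two-level bounds on marginals, and several estimates for an entropy-like function.

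We give a much shorter proof, and it settles Conjecture~\ref{conj}.

\begin{thm}\label{thm:main}
Let $\Delta\ge3$ and $q\ge\Delta+1$. On every tree of maximum degree at most $\Delta$, the uniform distribution on $q$-colorings has SSM with rate $1-\frac1{40\Delta}$ and constant $10\Delta$.
\end{thm}

Sections~\ref{sec:prelim} and~\ref{sec:simple} contain the entire proof for $q\ge\Delta+2$, and hence for the theorem of \cite{CLMM23}. They use no outside results. As in \cite{CLMM23}, the proof covers list colorings and also gives decay of total influence; see Theorem~\ref{thm:list}.

\subsection{Algorithmic applications for sampling colorings}

The \emph{Glauber dynamics} repeatedly picks a random vertex and gives it a random color not used by its neighbors. It is conjectured to mix rapidly on all graphs when $q\ge\Delta+2$ \cite{Jer95}. Recent work proves rapid mixing for $q\ge(1+\varepsilon)\Delta$ and large $\Delta$ under small constant lower bounds on the girth \cite{JMV26,CL26}. For girth large in terms of $\Delta$, the bound $q\ge\Delta+3$ was obtained in \cite{CLMM23} through a reduction to trees. That reduction now yields the conjectured number of colors.

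\begin{thm}\label{thm:glauber}
For $\Delta\ge3$ there is $\mathsf g=O(\Delta^2\log^2\Delta)$ with the following property. If $q\ge\Delta+2$ and $G$ is an $n$-vertex graph of maximum degree at most $\Delta$ and girth at least $\mathsf g$, then the uniform distribution on $q$-colorings of $G$ is $O_\Delta(1)$-spectrally independent, and the Glauber dynamics mixes in $O_\Delta(n\log n)$ steps.
\end{thm}

\subsection{Strong spatial mixing for the Potts model on trees}

The antiferromagnetic Potts model with parameter $\beta\in(0,1)$ gives an assignment of $q$ colors the weight $\beta^m$, where $m$ is its number of monochromatic edges. Wu, Xu, and Yang \cite{WXY26} recently proved that its uniqueness threshold on regular trees is $q=(1-\beta)\Delta$. On arbitrary trees, weak spatial mixing is known for $q\ge(1-\beta)(\Delta+5)+1$ \cite{CLMM23}. Bencs, Berrekkal, and Regts \cite{BBR23} proved SSM for $1-\beta\le\frac q\Delta(1-\frac C\Delta)$, where $C$ is an absolute constant, provided that $\Delta\ge\frac{e-1/2}{e-1}q$. Our proof carries over with a change of notation.

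\begin{thm}\label{thm:potts}
Let $\Delta\ge3$, $q\ge2$ and $\beta\in(0,1)$ satisfy $q\ge(1-\beta)(\Delta+1)$. On every tree of maximum degree at most $\Delta$, the antiferromagnetic Potts model has SSM with rate $1-\frac1{40\Delta}$ and constant $10\Delta$.
\end{thm}

\subsection{Organization of the paper}

Section~\ref{sec:outline} describes the argument and its debts to earlier work. Sections~\ref{sec:prelim} and~\ref{sec:simple} prove Theorem~\ref{thm:main} for $q\ge\Delta+2$. The later sections are extensions: Section~\ref{sec:girth} proves Theorem~\ref{thm:glauber}, Section~\ref{sec:tight} treats $q=\Delta+1$, and Section~\ref{sec:potts} proves Theorem~\ref{thm:potts}.

\section{Proof outline}\label{sec:outline}

We move the boundary condition along a smooth path and bound the speed at which each marginal moves. Describe a marginal $p$ by the numbers $a(\mfc)=-\ln(1-p(\mfc))$. The tree recursion adds these over the children and returns $e^{-\sum_i a_i(\mfc)}/Z$, where $Z$ is a normalizing constant. We track the two quantities
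\[
I=\sum_\mfc\frac{\dot a(\mfc)^2}{a(\mfc)}
\qquad\text{and}\qquad
W=2-\sum_\mfc a(\mfc).
\]
If a vertex has $\gamma$ more colors than children, then three short computations give
\[
I\le\frac{W}{1-2/Z}\,F,\qquad
F\le\frac1{eZ}\sum_i I_i,\qquad
\sum_i W_i\le eZ-2\gamma,
\]
where $F$ is the Fisher information of its marginal. So in each step, $I/W$ is multiplied by at most $(1-2\gamma/(eZ))/(1-2/Z)$. This is less than $1$ as soon as $\gamma>e$, and $q\ge\Delta+2$ gives $\gamma\ge3$.

\paragraph{Relation to earlier work.}
Contraction in an $L^2$ norm was used for this problem in \cite{EGHSV19}. Our starting point is \cite{CLMM23}. The quantity $I$ is a variant of the metric $\sum\dot p^2/(p(1-p)^2)$ used there, which comes from a potential of Lu and Yin \cite{LY13}. Our Cauchy--Schwarz step is adapted from \cite{CLMM23}, and the vertex weights of that paper are built from worst-case lower bounds on $W$. Weights that depend on the actual marginals appear in \cite{BBR23}. Viewing influences as derivatives with respect to external fields is standard.

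Two changes account for the simplification.
\begin{enumerate}
\item \textbf{The normalizing constant is kept as a parameter.} Both the gain and the loss in one step are proportional to $1/Z$, so a sharp estimate of $Z$ is never needed. The bound on $\sum_iW_i$ is a single tangent-line inequality. It replaces the two-level marginal bounds, the extremal product lemma, the amortized bound, and the entropy-like estimates of \cite{CLMM23}.
\item \textbf{We interpolate only once, at the boundary.} Every intermediate vector is then a probability distribution produced by the recursion. We need no potential function, subdistributions, matrix norms, or lower bounds on marginals to prove SSM.
\end{enumerate}

\section{Preliminaries}\label{sec:prelim}

All graphs are finite and have maximum degree at most $\Delta$, where $\Delta\ge3$. We write $S(u,K)$ for the set of vertices at distance exactly $K$ from $u$, and we set
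\[
\theta=1-\frac1{40\Delta},\qquad\text{so that}\qquad\theta^2\ge1-\frac1{20\Delta}.
\]

\subsection{List coloring and the tree recursion}

Each vertex $v$ has a list $\mcL_v$ with $|\mcL_v|\ge\deg(v)+1$, and $\mu$ is uniform over proper colorings from these lists. A \emph{pinning} $\tau$ is a proper coloring of some of the vertices from their lists, and the other vertices are \emph{free}. Every pinning extends greedily to a full coloring. Conditioning on $\tau$ amounts to deleting the pinned vertices and removing their colors from the lists of their neighbors. This never decreases $|\mcL_v|-\deg(v)$.

In a rooted tree, let $p_v$ be the marginal of $v$ in the subtree below $v$, extended by zero outside $\mcL_v$. Suppose that $v$ has list $\mcL$ and that its children have marginals $p_1,\dots,p_d$. The subtrees of the children interact only through $v$, so $p=p_v$ satisfies
\begin{equation}\label{eq:rec}
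p(\mfc)=\frac1Z\prod_{i=1}^d(1-p_i(\mfc))\quad(\mfc\in\mcL),
\qquad
Z=\sum_{\mfc\in\mcL}\prod_{i=1}^d(1-p_i(\mfc)).
\end{equation}
Write $|\mcL|=d+\gamma$. For any distributions $p_i$, each product lies between $1-\sum_ip_i(\mfc)$ and $1$. Hence
\begin{equation}\label{eq:Z}
\gamma\le Z\le d+\gamma
\qquad\text{and}\qquad
p(\mfc)\le\frac1Z\le\frac1\gamma.
\end{equation}
A vertex other than the root has $d=\deg(v)-1\le\Delta-1$ and $\gamma\ge2$, so its marginal has entries at most $1/2$. If $|\mcL_v|\ge\deg(v)+2$, then $\gamma\ge3$.

\subsection{The speed of a distribution}

Let $p$ be a distribution on colors that depends differentiably on a parameter $t$ in an open interval, and let a dot denote $d/dt$. At a time when all entries of $p$ are less than $1$, put $a(\mfc)=-\ln(1-p(\mfc))$ and
\[
F(p)=\sum_\mfc\frac{\dot p(\mfc)^2}{p(\mfc)},\qquad
I(p)=\sum_\mfc\frac{\dot a(\mfc)^2}{a(\mfc)},\qquad
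W(p)=2-\sum_\mfc a(\mfc).
\]
If $p(\mfc)=0$, then $\dot p(\mfc)=\dot a(\mfc)=0$, because a nonnegative function is at its minimum. We omit such terms from all sums.

\begin{lem}\label{lem:compare}
If all entries of $p$ are at most $s\le1/2$, then
\[
I(p)\le\frac{F(p)}{1-3s/2}
\qquad\text{and}\qquad
W(p)\ge\frac{1-3s/2}{1-s}\ge\frac12 .
\]
\end{lem}

\begin{proof}
The Taylor series gives $z+\frac{z^2}2\le-\ln(1-z)\le z+\frac{z^2}{2(1-z)}$ for $0\le z<1$. By the upper bound, $\sum_\mfc a(\mfc)\le1+\frac{s}{2(1-s)}$, which is the claim about $W$. Since $\dot a=\dot p/(1-p)$, we have
\begin{equation}\label{eq:phi}
I(p)=\sum_\mfc\frac{\dot p(\mfc)^2}{\varphi(p(\mfc))},
\qquad\text{where}\quad
\varphi(z)=-(1-z)^2\ln(1-z).
\end{equation}
By the lower bound, $\varphi(z)\ge z(1-z)^2(1+z/2)\ge z(1-3z/2)$. This gives the claim about $I$.
\end{proof}

\section{Strong spatial mixing for colorings on trees when $q\ge\Delta+2$}\label{sec:simple}

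Theorem~\ref{thm:main} is the case $\mcL_v=[q]$ of the first part of the following statement.

\begin{thm}\label{thm:list}
Consider list colorings of a tree in which $|\mcL_v|\ge\deg(v)+1$ for every $v$.
\begin{enumerate}
\item \textbf{Strong spatial mixing.} Let $\sigma,\tau$ be pinnings of the same set, let $r$ be a free vertex at distance $K$ from their nearest disagreement, and put $\eta=10\Delta\theta^K$. Then $\norm{\mu_r^\sigma-\mu_r^\tau}_{\TV}\le\eta$. If $K\ge2$, then moreover $\mu_r^\sigma(\mfc)\ge e^{-\eta}\mu_r^\tau(\mfc)$ for every color $\mfc$.
\item \textbf{Total influence decay.} For every pinning $\tau$, free vertex $r$, colors $\mfb,\mfc$ available at $r$, and $K\ge1$,
\[
\sum_{v\in S(r,K)}\norm{\mu_v^{\tau,r\gets\mfb}-\mu_v^{\tau,r\gets\mfc}}_{\TV}\le2\Delta\theta^K.
\]
\end{enumerate}
\end{thm}

The theorem follows from one estimate on the recursion.

\begin{prop}[One-step contraction]\label{prop:contract}
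Let $0\le d\le\Delta-1$ and $|\mcL|=d+\gamma$ with $\gamma\ge2$. Let $p_1,\dots,p_d$ be differentiable families of distributions, and define $p$ by \eqref{eq:rec}. Suppose that at some time each $p_i$ has entries at most $1/2$ and satisfies $I(p_i)\le M\,W(p_i)$, where $M\ge0$. Then at that time
\[
I(p)\le\theta^2M\,W(p).
\]
\end{prop}

We prove it here for $\gamma\ge3$. This is the only case that arises when $|\mcL_v|\ge\deg(v)+2$, and in particular when $q\ge\Delta+2$. The case $\gamma=2$ is proved in Section~\ref{sec:tight}.

\subsection{Contraction}

\begin{proof}[Proof of Proposition~\ref{prop:contract} for $\gamma\ge3$]
Put $a_i(\mfc)=-\ln(1-p_i(\mfc))$, $x(\mfc)=\sum_ia_i(\mfc)$ and $s=1/Z$. Then $p(\mfc)=se^{-x(\mfc)}$ for $\mfc\in\mcL$, and differentiating gives
\begin{equation}\label{eq:score}
\frac{\dot p(\mfc)}{p(\mfc)}=\E_p[\dot x]-\dot x(\mfc).
\end{equation}
Thus $F(p)=\Var_p(\dot x)$. By Cauchy--Schwarz and $xe^{-x}\le1/e$,
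\begin{equation}\label{eq:cs}
F(p)\le\sum_{\mfc\in\mcL}p(\mfc)\,\dot x(\mfc)^2
\le\sum_{\mfc\in\mcL}se^{-x(\mfc)}\,x(\mfc)\sum_i\frac{\dot a_i(\mfc)^2}{a_i(\mfc)}
\le\frac se\sum_iI(p_i).
\end{equation}
By $2-x\le e^{1-x}$,
\begin{equation}\label{eq:tangent}
\sum_iW(p_i)\le2d-\sum_{\mfc\in\mcL}x(\mfc)
=\sum_{\mfc\in\mcL}\bigl(2-x(\mfc)\bigr)-2\gamma
\le\frac es-2\gamma.
\end{equation}
Together with the hypothesis, these give $F(p)\le(1-2\gamma s/e)M$.

By \eqref{eq:Z}, the entries of $p$ are at most $s\le1/3$. Lemma~\ref{lem:compare} and the inequality $(1-3s/2)^2\ge(1-s)(1-2s)$ now give
\[
\frac{I(p)}{W(p)}\le\frac{F(p)}{1-2s}
\le\frac{1-2\gamma s/e}{1-2s}\,M
\le\Bigl(1-2\Bigl(\frac\gamma e-1\Bigr)s\Bigr)M.
\]
It remains to read off the rate. Since $\gamma\ge3$, we have $2(\gamma/e-1)\ge\gamma(\frac2e-\frac23)\ge\gamma/15$. Also $\gamma s\ge\frac\gamma{d+\gamma}\ge\frac3{\Delta+2}$ by \eqref{eq:Z}. So the factor multiplying $M$ is at most $1-\frac1{5(\Delta+2)}\le\theta^2$.
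\end{proof}

\subsection{From contraction to correlation decay}

\begin{lem}\label{lem:root}
Consider a tree rooted at $r$ with $|\mcL_v|\ge\deg(v)+1$ for all $v$, and let $k\ge1$. Give each vertex $v$ at depth $k$ an arbitrary differentiable family of distributions $p_v$, and define $p_v$ at smaller depths by \eqref{eq:rec}. Suppose that at some time each $p_v$ at depth $k$ has entries at most $1/2$ and $F(p_v)\le N$. Then at that time, for all $\mfb,\mfc\in\mcL_r$,
\[
\left|\frac d{dt}\ln\frac{p_r(\mfb)}{p_r(\mfc)}\right|\le\Delta\sqrt{8N}\,\theta^{k-1}.
\]
\end{lem}

\begin{proof}
At depth $k$ we have $I\le4N\le8N\,W$ by Lemma~\ref{lem:compare}. Apply Proposition~\ref{prop:contract} level by level, noting that entries stay at most $1/2$ by \eqref{eq:Z}. Each child $i$ of the root then satisfies $I(p_i)\le M\,W(p_i)$ with $M=8N\theta^{2(k-1)}$. By Cauchy--Schwarz,
\[
\Bigl(\sum_\mfa|\dot a_i(\mfa)|\Bigr)^2\le I(p_i)\sum_\mfa a_i(\mfa)\le M\,W(p_i)\bigl(2-W(p_i)\bigr)\le M.
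\]
The lemma follows because $\ln(p_r(\mfb)/p_r(\mfc))=\sum_i(a_i(\mfc)-a_i(\mfb))$ and $r$ has at most $\Delta$ children.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
In both parts, delete the pinned vertices, update the lists, and keep only the component of $r$, rooted at $r$.

\emph{Strong spatial mixing.} We may assume $K\ge2$, since otherwise $\eta>1$. The lists obtained from $\sigma$ and $\tau$ agree at all depths up to $K-2$. For $v$ at depth $k=K-1$, let $p_v^\sigma$ and $p_v^\tau$ be its two subtree marginals, and put
\[
p_v=t\,p_v^\sigma+(1-t)\,p_v^\tau.
\]
The entries of $p_v$ are at most $1/2$. As $t$ goes from $0$ to $1$, the resulting $p_r$ moves continuously from $\mu_r^\tau$ to $\mu_r^\sigma$ and stays positive on $\mcL_r$. Since $|\dot p_v(\mfc)|\le\max\{p_v^\sigma(\mfc),p_v^\tau(\mfc)\}$, for $0<t<1$ we have
\[
F(p_v)\le\sum_\mfc\left(\frac{p_v^\sigma(\mfc)}t+\frac{p_v^\tau(\mfc)}{1-t}\right)=\frac1{t(1-t)}.
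\]
Integrate Lemma~\ref{lem:root}, using $\int_0^1dt/\sqrt{t(1-t)}=\pi$. Each $\ln(p_r(\mfb)/p_r(\mfc))$ changes by at most $\sqrt8\,\pi\Delta\theta^{K-2}\le\eta$. So the ratios $\mu_r^\sigma(\mfc)/\mu_r^\tau(\mfc)$, $\mfc\in\mcL_r$, are within a factor $e^\eta$ of each other. One of them is at least $1$, so all are at least $e^{-\eta}$. In particular, the total variation distance is at most $1-e^{-\eta}\le\eta$.

\emph{Total influence decay.} Pinned vertices and vertices outside the component of $r$ contribute nothing. For $v$ at depth $K$, let $E_v$ be the set of colors that are more likely at $v$ under $r\gets\mfb$ than under $r\gets\mfc$. For a coloring $X$, let $f(X)$ count the vertices $v$ at depth $K$ with $X_v\in E_v$. The sum to be bounded equals $\E[f\mid X_r=\mfb]-\E[f\mid X_r=\mfc]$.

Reweight each coloring $X$ by $e^{tf(X)}$. The recursion \eqref{eq:rec} still holds at depths less than $K$, and the difference above equals $\frac d{dt}\ln(p_r(\mfb)/p_r(\mfc))$ at $t=0$. At depth $K$, the reweighting multiplies $p_v(\mfa)$ by $e^t$ for $\mfa\in E_v$ and then normalizes. So $F(p_v)$ is the variance of the indicator of $E_v$, which is at most $1/4$. Lemma~\ref{lem:root} at $t=0$ gives the bound $\sqrt2\,\Delta\theta^{K-1}\le2\Delta\theta^K$.
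\end{proof}

\section{Sampling colorings on large-girth graphs}\label{sec:girth}

In this section we prove Theorem~\ref{thm:glauber}. The reduction to trees is due to \cite{CLMM23}. We include a condensed proof, with Lipschitz functions in place of couplings. Throughout, $\mu$ is uniform on the $q$-colorings of $G$ and $q\ge\Delta+2$.

For a pinning $\tau$, the \emph{influence matrix} is indexed by pairs consisting of a free vertex and a color available to it. Its entry at $((u,\mfb),(v,\mfa))$ is $\mu_v^{\tau,u\gets\mfb}(\mfa)-\mu_v^\tau(\mfa)$ if $u\ne v$, and zero if $u=v$. The distribution $\mu$ is \emph{$C$-spectrally independent} if all these matrices have largest eigenvalue at most $C$ \cite{ALO20}. We use the following published result.

\begin{thm}[\cite{CLV21}]\label{thm:clv}
Let $q\ge\Delta+2$. Suppose that $\mu$ is $C$-spectrally independent and that every nonzero conditional marginal $\mu_v^\tau(\mfc)$ is at least $\kappa>0$. Then the Glauber dynamics mixes in $O_{\Delta,C,\kappa}(n\log n)$ steps.
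\end{thm}

\subsection{Influence decay on graphs of large girth}

\begin{lem}\label{lem:sphere}
Let $K>R\ge2$, and let $G$ have girth at least $2K+2$. For every pinning $\tau$, free vertex $u$ and available colors $\mfb,\mfc$,
\[
\sum_{v\in S(u,R)}\norm{\mu_v^{\tau,u\gets\mfb}-\mu_v^{\tau,u\gets\mfc}}_{\TV}
\le\varepsilon:=20\Delta^{R+1}\theta^K+2\Delta\theta^R.
\]
\end{lem}

\begin{proof}
Let $\sigma$ range over the feasible colorings of the free vertices of $S(u,K)$. The ball of radius $K$ around $u$ induces a tree, and given $\sigma$ its coloring is independent of the rest of $G$. So Theorem~\ref{thm:list}(1), averaged over the second pinning, gives $\mu_u^{\tau,\sigma}(\mfb)\ge e^{-\eta}\mu_u^\tau(\mfb)$ with $\eta=10\Delta\theta^K$. By Bayes' rule, $\mu^{\tau,u\gets\mfb}(\sigma)\ge e^{-\eta}\mu^\tau(\sigma)$, so these two laws of $\sigma$ are within $\eta$ in total variation.

Hence $\mu_v^{\tau,u\gets\mfb}$ is within $\eta$ of $\sum_\sigma\mu^\tau(\sigma)\mu_v^{\tau,\sigma,u\gets\mfb}$, and the same holds for $\mfc$. Making these replacements for all $v\in S(u,R)$ costs at most $2\eta\Delta^R$. For each $\sigma$, the remaining sum over $v$ is at most $2\Delta\theta^R$ by Theorem~\ref{thm:list}(2).
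\end{proof}

\subsection{Decay of influences implies spectral independence}

\begin{proof}[Proof of Theorem~\ref{thm:glauber}]
Choose $R=O(\Delta\log\Delta)$ and then $K=O(\Delta R\log\Delta)$ so that the number $\varepsilon$ in Lemma~\ref{lem:sphere} satisfies $\varepsilon(1+R\ln\Delta)\le1/2$. Set $\mathsf g=2K+2$.

Let $D\le n$ be the supremum of $\E^{\tau,u\gets\mfb}f-\E^{\tau,u\gets\mfc}f$ over all pinnings $\tau$, free vertices $u$, available colors $\mfb,\mfc$, and functions $f$ that are $1$-Lipschitz in the Hamming distance. Let $D_m$ be the same supremum restricted to cases where $S(u,R)$ has at most $m$ free vertices. If it has none, the color of $u$ affects only vertices at distance less than $R$, so $D_0\le\Delta^R$.

Suppose that it has exactly $m\ge1$ free vertices. By Lemma~\ref{lem:sphere}, one of them, say $v$, has $\norm{\mu_v^{\tau,u\gets\mfb}-\mu_v^{\tau,u\gets\mfc}}_{\TV}\le\varepsilon/m$. Since $v$ is not adjacent to $u$, the same colors $\mfa$ are available to it in both cases. Dropping $\tau$ from the notation,
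\[
\E^{u\gets\mfb}f-\E^{u\gets\mfc}f
=\sum_\mfa\mu_v^{u\gets\mfb}(\mfa)\bigl(\E^{u\gets\mfb,v\gets\mfa}f-\E^{u\gets\mfc,v\gets\mfa}f\bigr)
+\sum_\mfa\bigl(\mu_v^{u\gets\mfb}(\mfa)-\mu_v^{u\gets\mfc}(\mfa)\bigr)\E^{u\gets\mfc,v\gets\mfa}f.
\]
The first sum is at most $D_{m-1}$. The second is at most $\varepsilon D/m$, because $\E^{u\gets\mfc,v\gets\mfa}f$ varies by at most $D$ with $\mfa$. Thus $D_m\le D_{m-1}+\varepsilon D/m$. Summing over $m\le\Delta^R$ gives $D\le\Delta^R+D/2$, so $D\le2\Delta^R$.

Now let $f$ count the vertices $v\ne u$ with $X_v\in E_v$, with $E_v$ chosen as in the proof of Theorem~\ref{thm:list}(2). This gives $\sum_{v\ne u}\lVert\mu_v^{\tau,u\gets\mfb}-\mu_v^{\tau,u\gets\mfc}\rVert_{\TV}\le D$. Since $\mu_v^\tau$ is a mixture of the $\mu_v^{\tau,u\gets\mfc}$, every row of the influence matrix has absolute sum at most $2D$. Hence $\mu$ is $4\Delta^R$-spectrally independent.

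Finally, pinning all vertices at distance at least $2$ from $v$ leaves a star in which each leaf has at least two colors. By \eqref{eq:rec} and averaging, we may take $\kappa=2^{-\Delta}/q$. For $q\le2\Delta$, Theorem~\ref{thm:clv} gives mixing in $O_\Delta(n\log n)$ steps. For $q>2\Delta$, this bound holds on all graphs by the classical coupling argument \cite{Jer95,BD97}.
\end{proof}

\section{Tighter bounds for contraction}\label{sec:tight}

We now prove Proposition~\ref{prop:contract} for all $\gamma\ge2$, which completes Theorems~\ref{thm:main} and~\ref{thm:list}. The earlier proof has slack because its two worst cases occur at different colors. The bound $xe^{-x}\le1/e$ is tight at $x=1$, while $p(\mfc)\le s$ is tight at $x=0$. The following lemma lets us use this. Recall the function $\varphi$ from \eqref{eq:phi}.

\begin{lem}\label{lem:scalar}
If $0<z\le s\le1/2$, then
\[
\max\Bigl\{1,\frac{15z}{8s}\Bigr\}\cdot\frac{\varphi(z)}z\ge1-\frac{4s}5.
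\]
\end{lem}

\begin{proof}
Let $z_0=\min\{z,8s/15\}$, so that the left side equals $\varphi(z)/z_0$. Let $\chi(y)=y(1-3y/2)$. It suffices to show $\varphi(z)\ge\chi(z_0)$, since $\chi(z_0)/z_0\ge1-4s/5$.

We saw in Lemma~\ref{lem:compare} that $\varphi\ge\chi$. The function $\chi$ increases up to its maximum $\chi(1/3)=1/6$, which settles the case $z\le1/3$. On $[1/3,1/2]$, the function $\varphi$ is concave because $\varphi''(z)=-2\ln(1-z)-3<0$. At the endpoints, $\varphi(1/3)\ge1/6$ and $\varphi(1/2)=(\ln2)/4>1/6$. So $\varphi(z)\ge1/6\ge\chi(z_0)$ on this interval.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:contract} for $\gamma\ge2$]
Keep the notation $a_i,x,s$, where now $s\le1/2$. Equations \eqref{eq:score} and \eqref{eq:tangent} still hold. Since $\sum_\mfc\dot p(\mfc)=0$, equation \eqref{eq:score} gives $F(p)=-\sum_\mfc\sum_i\dot p(\mfc)\dot a_i(\mfc)$. We replace \eqref{eq:cs} by the termwise AM--GM bound
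\[
2\,|\dot p(\mfc)\dot a_i(\mfc)|\le\frac1{eZ}\cdot\frac{\dot a_i(\mfc)^2}{a_i(\mfc)}+eZ\,a_i(\mfc)\,\dot p(\mfc)^2.
\]
Put $h(\mfc)=eZ\,x(\mfc)p(\mfc)=x(\mfc)e^{1-x(\mfc)}$. Summing over $i$ and $\mfc$, rearranging, and applying \eqref{eq:tangent} gives
\begin{equation}\label{eq:amgm}
\sum_{\mfc\in\mcL}\bigl(2-h(\mfc)\bigr)\frac{\dot p(\mfc)^2}{p(\mfc)}
\le\frac se\sum_iI(p_i)\le\Bigl(1-\frac{2\gamma s}e\Bigr)M.
\end{equation}
The minimum of $2e^x-ex$ is $e\ln2>15/8$. Therefore
\begin{equation}\label{eq:h}
2-xe^{1-x}\ge\max\Bigl\{1,\frac{15}8e^{-x}\Bigr\}\qquad(x\ge0).
\end{equation}
As $e^{-x(\mfc)}=p(\mfc)/s$, Lemma~\ref{lem:scalar} and \eqref{eq:phi} show that the left side of \eqref{eq:amgm} is at least $(1-4s/5)I(p)$. By Lemma~\ref{lem:compare},
\[
\Bigl(1-\frac{4s}5\Bigr)W(p)\ge\Bigl(1-s+\frac s5\Bigr)\frac{1-3s/2}{1-s}\ge1-\frac{3s}2+\frac s{10}=1-\frac{7s}5.
\]
Since $2\gamma/e\ge4/e>7/5$, we conclude that
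\[
\frac{I(p)}{W(p)}\le\frac{1-2\gamma s/e}{1-7s/5}\,M\le\Bigl(1-\Bigl(\frac{2\gamma}e-\frac75\Bigr)s\Bigr)M.
\]
Finally, $\frac{2\gamma}e-\frac75\ge\gamma(\frac2e-\frac7{10})\ge\frac\gamma{30}$ and $\gamma s\ge\frac\gamma{d+\gamma}\ge\frac2{\Delta+1}$. So the factor multiplying $M$ is at most $1-\frac1{15(\Delta+1)}\le1-\frac1{20\Delta}\le\theta^2$.
\end{proof}

\section{Strong spatial mixing on trees for antiferromagnetic Potts}\label{sec:potts}

\begin{proof}[Proof of Theorem~\ref{thm:potts}]
Let $\alpha=1-\beta$. Deleting the pinned vertices leaves each free vertex with a field $\lambda(\mfc)=\beta^{j(\mfc)}$, where $j(\mfc)$ is its number of pinned neighbors of color $\mfc$. The recursion becomes
\[
p(\mfc)=\frac{\lambda(\mfc)}Z\prod_{i=1}^d(1-\alpha p_i(\mfc)).
\]
Consider a non-root vertex with $d$ free children, and define the real number $\gamma$ by $\sum_\mfc\lambda(\mfc)=\alpha(d+\gamma)$. The vertex has at most $\Delta-1-d$ pinned neighbors, and $\beta^j\ge1-\alpha j$. Hence $\sum_\mfc\lambda(\mfc)\ge q-\alpha(\Delta-1-d)$, which gives $\gamma\ge2$. As in \eqref{eq:Z}, $\alpha\gamma\le Z\le\alpha(d+\gamma)$. Thus $s:=\alpha/Z$ lies in $[\frac1{d+\gamma},\frac1\gamma]$, and $\alpha p(\mfc)\le s\le1/2$.

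Keep the definition of $F$, and redefine
\[
a(\mfc)=-\ln(1-\alpha p(\mfc)),\qquad
I(p)=\frac1\alpha\sum_\mfc\frac{\dot a(\mfc)^2}{a(\mfc)}=\sum_\mfc\frac{\alpha\,\dot p(\mfc)^2}{\varphi(\alpha p(\mfc))},\qquad
W(p)=2-\frac1\alpha\sum_\mfc a(\mfc).
\]
From now on, bounds on entries refer to $\alpha p$. Lemma~\ref{lem:compare} holds with the same proof. With $x=\sum_ia_i$ we have $\alpha p(\mfc)=s\lambda(\mfc)e^{-x(\mfc)}$, so \eqref{eq:score} holds. Since $\lambda\le1$,
\[
eZ\ge\sum_\mfc\lambda(\mfc)\bigl(2-x(\mfc)\bigr)\ge2\alpha(d+\gamma)-\sum_\mfc x(\mfc),
\]
which gives $\sum_iW(p_i)\le e/s-2\gamma$ as in \eqref{eq:tangent}. The AM--GM step then yields \eqref{eq:amgm} with $h=\lambda xe^{1-x}$. By \eqref{eq:h} and $\lambda\le1$, we have $2-h(\mfc)\ge\max\{1,15\alpha p(\mfc)/(8s)\}$. So Lemma~\ref{lem:scalar} applies with $z=\alpha p(\mfc)$, and the rest of Section~\ref{sec:tight} gives Proposition~\ref{prop:contract} unchanged.

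In Lemma~\ref{lem:root}, the fields do not depend on $t$, and the Cauchy--Schwarz bound only gains a factor $\alpha^2\le1$. The interpolation in the proof of Theorem~\ref{thm:list}(1) preserves $\alpha p_v\le1/2$, and the fields agree at all depths up to $K-2$. That proof therefore gives the theorem.
\end{proof}

\section{Conclusion and open problems}

Theorem~\ref{thm:main} determines the number of colors needed for SSM on trees. For the Potts model, our argument does not cover the range $(1-\beta)\Delta<q<(1-\beta)(\Delta+1)$. For sampling, it remains to be seen whether Theorem~\ref{thm:glauber} holds with a girth bound independent of $\Delta$.

\end{document}
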